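\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Hess}{\operatorname{Hess}}

\title[Hyperbolic plane bundles]{A Milnor--Wood inequality with constant $7/9$ for hyperbolic plane bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Our aim is to bound the Euler number $e$ of a plane bundle over a closed surface $\Sigma$ whose total space is a hyperbolic four-manifold. Gromov, Lawson and Thurston \cite{GLT} conjectured that $|e|\le|\chi(\Sigma)|$. In the form in which the conjecture is often stated \cite{AC,AGG}, this condition is both necessary and sufficient for a complete hyperbolic metric to exist. We decide both halves for geometrically finite metrics. The condition is necessary, but in no genus is it sufficient, and the conjectured constant is not even asymptotically the right one.

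To state the result, let $\Sigma$ be a closed oriented surface of genus at least two, and let $E\to\Sigma$ be an oriented $\R^2$-bundle with Euler number $e$. Let $H$ be real hyperbolic four-space and $G=SO_0(4,1)$. The critical exponent $\delta$ of a discrete group $\Gamma\subset G$ is the infimum of the $s$ for which $\sum_{\gamma}\exp(-s\,d(o,\gamma o))$ converges. If $\Gamma$ is non-elementary, geometrically finite and not a lattice, then $\delta$ is the Hausdorff dimension of its limit set, and $\delta<3$ \cite{Su,Tu}.

\begin{theorem}
\label{thm-main}
Let $\Gamma\subset G$ be torsion-free and geometrically finite, and suppose that $\Gamma\backslash H$ is homeomorphic to $E$. Then
\begin{enumerate}
\item $\displaystyle |e|\le\Big(1-\frac{\delta+1}{2\delta^2}\Big)\,|\chi(\Sigma)|$.
\item In particular, $|e|<\frac79\,|\chi(\Sigma)|$.
\end{enumerate}
\end{theorem}

Parabolic elements are allowed. Fuchsian groups, for which $\delta=1$ and $e=0$, give equality in (1). One can also read (1) as a lower bound for the dimension of the limit set. For instance, $|e|\ge\frac35|\chi(\Sigma)|$ forces $\delta>1.9$. For the existence half of the conjecture we get the following answer.

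\begin{corollary}
None of the bundles with $\frac79|\chi(\Sigma)|\le |e|\le|\chi(\Sigma)|$ has a geometrically finite hyperbolic metric. In every genus these include the tangent bundle of $\Sigma$.
\end{corollary}

\begin{question}
Does Theorem~\ref{thm-main} hold for all complete hyperbolic metrics? Our proof needs the conformal boundary, and we prove nothing about geometrically infinite metrics. For them both halves of the conjecture remain open.
\end{question}

The first examples with $e\ne0$ are in \cite{GLT,Ka1,Ku}. Luo \cite{Lu} reached the ratio $|e/\chi|=1/2$, and Anan'in and Chiovetto \cite{AC} reached $3/5$, the largest value we know. Bronstein \cite{Br} constructed examples from superminimal surfaces. In the other direction, Kapovich \cite{Ka2} bounded $|e|$ by a rapidly growing function of the genus, and Ho \cite{Ho} gave bounds under additional hypotheses.

Our model is the Milnor--Wood inequality of Garc\'ia-Prada and Toledo \cite{GT}. They lift a harmonic map to the twistor space of quaternionic hyperbolic space, express a characteristic number through the invariant closed two-form there, and estimate that form pointwise along the lift. We do this for the quaternionic hyperbolic line, which is $H$. The resulting bound on the normal Euler number of a closed minimal surface is well known \cite{ES,FP,Fr}. It does not bound $e$, because minimal surfaces have double points.

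Most of our work therefore goes into finding minimal surfaces with the right normal Euler number. We use a degree theory in the tradition of \cite{TT,Wh}. The idea of grading the count by this number is due to Fine \cite{Fi}, who carried it out for discs in $H$ and, following \cite{EkS}, predicted a relation with skein theory. Our computation imitates the light bulb argument for skein modules of $S^1\times S^2$ \cite{HP}. Finally, the passage from the constant $1$ to $7/9$ comes from a lower bound for area. It refines Katok's inequality \cite{Kt} for minimal surfaces by means of the spherical embeddings of Besson, Courtois and Gallot \cite{BCG}.

\begin{question}
What is the supremum of $|e/\chi|$ over geometrically finite examples? It lies between $3/5$ and $7/9$.
\end{question}

\section{Hyperbolic Four-Space and its Twistor Space}

We use the Poincar\'e ball model of $H$, with curvature $-1$. If $M=\Gamma\backslash H$ and $\Omega\subset S^3$ is the domain of discontinuity of $\Gamma$, we write $\overline M=\Gamma\backslash(H\cup\Omega)$. Throughout, $F$ is a compact connected oriented surface with non-empty boundary and $\chi(F)<0$. We put $\Lambda=\pi_1(F)$, and $\rho:\Lambda\to G$ is a homomorphism, not necessarily discrete.

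\begin{definition}
A \emph{framed curve} is a $\rho$-equivariant immersion $c:\partial\tilde F\to H$, together with an equivariant vector field $\xi$ along $c$ that is nowhere tangent to $c$. Framed curves in $S^3$ are defined in the same way.

A \emph{spanning surface} of $c$ consists of a conformal structure on $F$, a smooth equivariant map $u:\tilde F\to H$ that is harmonic and weakly conformal, and a $\Lambda$-equivariant map $\phi$ that is an increasing diffeomorphism of each component of $\partial\tilde F$. We require that $u=c\circ\phi$ on $\partial\tilde F$ and that $\xi\circ\phi$ be nowhere tangent to $u$.
\end{definition}

A spanning surface is an immersion except at finitely many interior branch points. If there are none, $e(u)$ denotes the Euler number of its normal bundle over $F$ relative to $\xi$. With $A$ the second fundamental form, the Gauss curvature is $K=-1-\frac12|A|^2$. The Gauss--Bonnet formula, with or without branch points, gives
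\begin{equation}
\label{eq-gb}
\Area(u)+\frac12\int_F|A|^2\le 2\pi|\chi(F)|+(\text{total curvature of $c$ over }\partial F).
\end{equation}

When $\rho$ is faithful and discrete, we regard $c$ and $u$ as maps to $M_\rho=\rho(\Lambda)\backslash H$. We then call $c$ \emph{convex} if it lies in a level set of a smooth convex function $f$ on $M_\rho$ such that $df\neq0$, $\Hess f>0$ and $df(\xi)=0$ along $c$.

\begin{lemma}
\label{lem-hopf}
Let $c$ be convex. Let $u$ be smooth, equivariant, harmonic and weakly conformal, with $u=c\circ\phi$ on the boundary, where $\phi$ is only assumed smooth, equivariant and non-decreasing. Then the outward derivative of $f\circ u$ is positive along $\partial F$, and $u$ is a spanning surface.
\end{lemma}

\begin{proof}
The function $f\circ u$ is subharmonic, and constant on $\partial F$. It is not constant on $F$, because $\Hess f>0$ along $c$. Hopf's boundary lemma gives the first assertion. Conformality then gives $\phi'>0$. The tangent plane of $u$ meets $\ker df$ only in the tangent line of $c$, so it does not contain $\xi$.
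\end{proof}

Convex curves are obtained from curves at infinity. A \emph{height} on $M$ is a function $h=k/r$, where $r$ is a defining function of $\partial\overline M$ and $k\ge0$ is smooth and compactly supported on $\overline M$. In upper half-space coordinates $h=k_1/x_4$ with $k_1$ smooth. Since $\Hess(1/x_4)=g/x_4$, while $dk_1$ and $\Hess k_1$ have hyperbolic norm $O(x_4)$, we have
$$
\Hess h=hg+O(1),\qquad |dh|=h+O(1).
$$
So $h$ is strictly convex and has no critical points where $h\ge T_0$, for some $T_0$. Let $\zeta$ be a smooth convex function that vanishes on $(-\infty,T_0]$ and has $\zeta'>0$ elsewhere. Then $f=\zeta\circ h$ is convex on all of $M$.

Near a compact subset of $\partial\overline M$ on which $k>0$, the gradient lines of $h$ are transverse to $\partial\overline M$. For large $T$ they carry a framed curve $c$ in that subset to a convex framed curve $c^T$ in $\{h=T\}$. For large $T$ the curve $c^T$ depends only on $h$ near $c$, and the construction commutes with local isometries that preserve $h$.

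Let $Z\to H$ be the \emph{twistor space}, that is, the bundle of orthogonal complex structures $J$ compatible with the orientation. It is the space $D^1$ of \cite{GT}. The pull-back of $TH$ to $Z$ is a Hermitian bundle of rank two, with the connection obtained by projecting the Levi-Civita connection. Let $L$ be its determinant, and let $\omega$ be $-2\pi$ times the Chern form of $L$. Up to a constant, $\omega$ is the pseudo-K\"ahler form of \cite{GT} and the symplectic form of \cite{Re}. These objects descend to any quotient of $H$.

An oriented immersed surface $u$ has a lift $J_u$ to $Z$, given by rotation through a right angle in the tangent plane and in the normal plane.

\begin{lemma}
\label{lem-twistor}
\begin{enumerate}
\item We have $\omega=\omega_{\mathcal H}+\omega_{\mathcal V}$, where $\omega_{\mathcal H}$ is the horizontal form $\langle J\cdot,\cdot\rangle$ and $\omega_{\mathcal V}$ is a vertical form restricting to a round area form on each fiber.
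\item If $u$ is a minimal immersion with area form $da$, then $J_u^*\omega_{\mathcal H}=da$, $J_u^*\omega_{\mathcal V}\ge0$, and $|dJ_u|\le C(1+|A|)$ for a universal constant $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $J_u^*L$, with its connection, is the tensor product of the tangent and normal bundles of $u$. Hence $J_u^*\omega=-(K+K^\perp)\,da$, where $K^\perp$ is the normal curvature.

A two-form invariant under the isotropy group $U(2)$ is a combination of the horizontal and vertical forms in (1). A totally geodesic plane has horizontal lift, which determines the horizontal coefficient. The vertical coefficient is not zero because $L$ has degree $\pm2$ on the fibers.

For minimal $u$ we obtain $J_u^*\omega_{\mathcal V}=(\frac12|A|^2-K^\perp)\,da$. The Ricci equation gives $|K^\perp|=2|A_{11}\wedge A_{12}|\le\frac12|A|^2$. Finally, the vertical part of $dJ_u$ is linear in $A$.
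\end{proof}

The inequality $J_u^*\omega\ge da$ takes the place of the Schwarz lemma in \cite{GT}. We need its integrated form for surfaces with boundary.

\begin{theorem}
\label{thm-twistor}
Let $c$ be an embedded convex framed curve in $M_\rho$. Let $u$ be a spanning surface of $c$ that is a smooth limit of immersed spanning surfaces $u_i$ of framed curves converging to $c$, with $e(u_i)=d$. Then
$$
|d|+\frac{1}{2\pi}\Area(u)\le|\chi(F)|+C|\chi(F)|^{1/2}.
$$
The constant $C$ depends only on the isometry type of a neighborhood of $c$, equipped with $c$, $\xi$ and $f$.
\end{theorem}

\begin{proof}
Fix a closed tubular neighborhood $U$ of $c$ on which $\Hess f>0$. The Laplacian of $f\circ u$ is non-negative, and is bounded below by a positive constant on $u^{-1}U$. Its integral is at most $\int_c|df|$. Therefore $\Area(u^{-1}U)\le C$. By (\ref{eq-gb}) and the Cauchy--Schwarz inequality, for large $i$,
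\begin{equation}
\label{eq-collar}
\int_{u_i^{-1}U}(1+|A|)\le C|\chi(F)|^{1/2}.
\end{equation}

Over a point of $c$, the map $J\mapsto Jc'$ identifies the fiber of $Z$ with a sphere in $(c')^\perp$. Let $W\to c$ be the bundle of closed hemispheres $df(Jc')\le0$. By Lemma~\ref{lem-hopf}, $J_u(\partial F)$ lies in the interior of $W$, where $c'\wedge\xi$ is a nowhere vanishing section of $L$. Choose a unit section of $L$ over all of $W$ that is homotopic to this one over the interior. Its connection form gives a one-form $\beta_0$ on $W$ with $d\beta_0=\omega$. The relative Chern number of $J_{u_i}^*L$ is $\chi(F)+d$, and $J_{u_i}\to J_u$ smoothly near $\partial F$. Hence
\begin{equation}
\label{eq-chern}
2\pi(|\chi(F)|-d)=\lim_i\int_FJ_{u_i}^*\omega-\int_{\partial F}J_u^*\beta_0 .
\end{equation}

Extend the centers of the hemispheres to a section of $Z$ over $U$. In fiberwise polar coordinates about this section, $\omega_{\mathcal V}=a\sin\vartheta\,d\vartheta\wedge d\psi$ with $a>0$. Put
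$$
\beta=\kappa_1\,\kappa_2(\vartheta)\,a(1-\cos\vartheta)\,d\psi ,
$$
extended by zero on horizontal vectors. Here $\kappa_1:M_\rho\to[0,1]$ is supported in $U$ and equals $1$ near $c$, while $\kappa_2$ is non-increasing, equals $1$ on $[0,\pi/2]$ and vanishes near $\pi$.

The form $\beta_0-\beta$ is closed on each fiber of $W$. On $W$ it is therefore an exact form plus a bounded function times the pull-back of arc length on $c$. So replacing $\beta_0$ by $\beta$ changes (\ref{eq-chern}) by at most $C$. By Stokes' theorem the right side then becomes $\lim\int_FJ_{u_i}^*(\omega-d\beta)$.

The purely vertical part of $d\beta$ is $\lambda\omega_{\mathcal V}$ for a function $\lambda\le1$. Its other parts are bounded, are supported over $U$, and have at most one vertical argument. Lemma~\ref{lem-twistor} thus gives
$$
\int_FJ_{u_i}^*(\omega-d\beta)\ge\Area(u_i)-C\int_{u_i^{-1}U}(1+|A|).
$$
With (\ref{eq-collar}) this proves the inequality for $d$. Reversing the orientation of $H$ proves it for $-d$.
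\end{proof}

\section{Area and the Critical Exponent}

Let $M=\Gamma\backslash H$, and let $b\subset M$ be an embedded closed curve. Let $u:F\to M$ be harmonic and weakly conformal. Suppose that $\partial F$ has two components, which $u$ maps diffeomorphically onto $b$ with opposite orientations. Gluing them gives a closed oriented surface $\Sigma'$, with $\chi(\Sigma')=\chi(F)$, and a Lipschitz map $\Sigma'\to M$.

\begin{lemma}
\label{lem-area}
If $\pi_1(\Sigma')\to\Gamma$ is injective, then for every $s>\delta$,
$$
\Area(u)+\operatorname{length}(b)\ \ge\ 2\pi|\chi(F)|\,\frac{s+1}{2s^2}.
$$
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma$ define functions on $H$ by
$$
v_\gamma=\log\cosh d(\cdot,\gamma o),\qquad P=\sum_\gamma \exp(-sv_\gamma),\qquad \psi_\gamma=P^{-1/2}\exp(-sv_\gamma/2).
$$
Then $|dv_\gamma|\le1$ and $\Hess v_\gamma=g-dv_\gamma\otimes dv_\gamma$, so the series may be differentiated twice term by term. The function $P$ is $\Gamma$-invariant, and $\sum\psi_\gamma^2=1$.

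Restrict these functions to the minimal surface, where $\Delta v_\gamma=2-|\nabla v_\gamma|^2$, and put
$$
V=\sum\psi_\gamma^2|\nabla v_\gamma|^2-\Big|\sum\psi_\gamma^2\nabla v_\gamma\Big|^2 .
$$
Differentiation gives $\sum|\nabla\psi_\gamma|^2=s^2V/4$ and
$$
\Delta\log P=s^2V-2s+s\sum\psi_\gamma^2|\nabla v_\gamma|^2\ \ge\ s(s+1)V-2s .
$$
Since $|d\log P|\le s$, integration over $F$ yields
\begin{equation}
\label{eq-energy}
\int_F\sum|\nabla\psi_\gamma|^2\le\frac{s^2}{2(s+1)}\big(\Area(u)+\operatorname{length}(b)\big).
\end{equation}

Give $\Sigma'$ any hyperbolic metric, and regard the $\psi_\gamma$ as functions on its universal cover. The spectrum of the hyperbolic plane begins at $1/4$. Apply this to one $\psi_\gamma$ from each coset of $\pi_1(\Sigma')$ in $\Gamma$, and sum. After unfolding we get
$$
\int_{\Sigma'}\sum|\nabla\psi_\gamma|^2\ \ge\ \frac14\int_{\Sigma'}\sum\psi_\gamma^2=\frac\pi2|\chi(F)|.
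$$
The left side depends only on the conformal class. The conformal structure of $F$ is an almost everywhere limit of smooth conformal structures on $\Sigma'$ with uniformly bounded dilatation. By dominated convergence, the left side of (\ref{eq-energy}) is therefore at least $\frac\pi2|\chi(F)|$, and the lemma follows.
\end{proof}

\section{Counting Minimal Surfaces}

Fix disjoint arcs $a_1,\dots,a_m$ that cut $F$ into hexagons. An \emph{orthogeodesic} is a geodesic arc perpendicular to the boundary at both ends. The lengths $\ell=(\ell_1,\dots,\ell_m)\in\R_+^m$ of the orthogeodesics homotopic to the $a_j$ are global coordinates on the Teichm\"uller space of $F$. Choose a smooth family $g_\ell$ of hyperbolic metrics with geodesic boundary in which $a_j$ is itself the orthogeodesic of length $\ell_j$. From now on the conformal structure of a spanning surface is that of some $g_\ell$.

\begin{definition}
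A \emph{problem} consists of a homomorphism $\rho$, a smooth family of framed curves $c_y$ indexed by an open cube $Y\subset\R^k$, and a smooth map $\Theta:Y\times\R_+^m\to\R^k$. A \emph{solution} is a point $y$ together with a spanning surface $(\ell,u,\phi)$ of $c_y$ such that $\Theta(y,\ell)=0$. Solutions carry the $C^\infty$ topology. A \emph{block} is a compact open set of solutions.
\end{definition}

When $k=0$, a problem is just a framed curve.

\begin{lemma}
\label{lem-count}
To each block $\mathcal K$ one can attach $Q(\mathcal K)\in\mathbb F_2[t,t^{-1}]$, depending only on the problem near $\mathcal K$, with the following properties.
\begin{enumerate}
\item Given a smooth path of problems, indexed by $s\in[0,1]$, and a compact open subset $\mathcal K$ of its total space of solutions, $Q(\mathcal K_s)$ is independent of $s$.
\item If $t^d$ occurs in $Q(\mathcal K)$, then some surface in $\mathcal K$ is a smooth limit of immersed spanning surfaces with Euler number $d$, whose framed curves also converge.
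\item If $k=0$ and $\mathcal K$ is a single immersion $u$ with no non-zero Jacobi field vanishing on $\partial F$, then $Q(\mathcal K)=t^{e(u)}$.
\item If $\Theta$ depends only on $y$ and has finitely many zeros, all non-degenerate, then $Q(\mathcal K)$ is the sum of the counts for the curves $c_y$ at these zeros.
\end{enumerate}
\end{lemma}

The main point is that branch points occur in codimension two. For discs in Euclidean space this is due to B\"ohme and Tromba \cite{BT}; see also \cite{Fi}.

\begin{proof}
Consider a path of problems. Identify the flat $H$-bundles over $F$ by a smooth family of fiberwise isometries, and trivialize $c_{s,y}^*TH$ over $\partial F$. Let $\mathcal E$ be a separable Hilbert space, continuously and densely embedded in $C^\infty(\partial F,\R^4)$. For small $(\eta,\kappa)\in\mathcal E\times\R^k$ we perturb the whole path, replacing $c$ by $\exp_c\eta$ and $\Theta$ by $\Theta-\kappa$, and transporting the framing by parallel translation.

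The tuples $(s,y,\ell,\eta,\kappa,u,\phi)$, with $u$ and $\phi$ of class $C^{q,\alpha}$ and $u=c\circ\phi$ on the boundary, form a Banach manifold. Here $q\ge2$ may be taken as large as needed. The conditions that $u$ be harmonic and that its normal derivative be orthogonal to $c$ form an elliptic boundary problem, of Dirichlet type normal to $c$ and of Neumann type along $c$. When they hold, the Hopf differential of $u$ is holomorphic and real on the boundary, so its vanishing amounts to $m$ real equations. The same is true of the linearized equations at a solution.

The system is thus Fredholm for fixed $(\eta,\kappa)$, and its solutions are smooth. Fredholm maps are locally proper. So a compact open set $\mathcal K$ of solutions has a neighborhood $\mathcal U$ in which, for small $(\eta,\kappa)$, the solutions form a compact set, and they approach $\mathcal K$ as $(\eta,\kappa)\to0$.

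\emph{A surjectivity statement.} Let $u$ be a solution with branch points $z_1,\dots,z_r$, where $r\ge0$. Since $\partial u$ is a holomorphic section, the splitting $u^*TH=\tau\oplus\nu$ into tangent and normal parts extends smoothly over the $z_i$. The Jacobi operator $\mathcal L$ on $\nu$, written with respect to $g_\ell$, is then a self-adjoint operator of Laplace type with smooth coefficients. Let $\dot\eta^\perp$ denote the $\nu$-component of the variation of the curve caused by $\dot\eta$. We claim that
\begin{equation}
\label{eq-onto}
(\dot\eta,v)\longmapsto\big(\mathcal Lv,\ v|_{\partial F}-\dot\eta^\perp,\ \nabla v(z_1),\dots,\nabla v(z_r)\big)
\end{equation}
is onto.

By elliptic regularity we may work with $v\in W^{2,p}$, $p>2$. In $v$ alone the operator is Fredholm of index $-4r$, so the range is closed. Let $(w,\mu,\lambda)$ annihilate the range, with $w\in L^{p'}$. Varying $\dot\eta$ gives $\mu=0$. Varying $v$ away from the $z_i$ then shows that $\mathcal Lw=0$ there and that $w$ has zero Cauchy data on $\partial F$. By unique continuation \cite{Ar}, $w=0$. Hence $\lambda=0$, which proves the claim.

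\emph{Immersed solutions.} The solutions near an immersed one are the normal graphs with zero mean curvature that have the prescribed boundary and satisfy $\Theta=\kappa$, where $\ell$ is a smooth function of the graph. Apply (\ref{eq-onto}) with $r=0$, and note that $\kappa$ is free. It follows that the immersed solutions form a Banach manifold, on which $s$ is a submersion, and that the projection to $(s,\eta,\kappa)$ is Fredholm of index zero.

\emph{Branched solutions.} Fix $r\ge1$ and branching orders $m_1,\dots,m_r$. Add the points $z_i$ as variables, and add the equations saying that the derivatives of $u$ of orders $1,\dots,m_i$ vanish at $z_i$. Let $\mathcal T$ be the kernel of the linearized system at a solution with exactly this branching. The linearization has closed range of finite codimension. Composing the equations with a projection onto this range shows that the nearby solutions lie in a $C^1$ submanifold with tangent space $\mathcal T$. We show that the Fredholm projection $\mathcal T\to\mathcal E\times\R^k$ has negative index.

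Let $\mathcal T_0\subset\mathcal T$ be defined by $\dot s=0$ and $\dot y=0$. Its codimension is at most $k+1$. For an element of $\mathcal T_0$, let $X$ be the variation of $u$, let $v$ be the normal part of $X$, and let $w_i\in\tau_{z_i}$ be the tangential part of $X(z_i)$. Then $\mathcal Lv=0$ and $v|_{\partial F}=\dot\eta^\perp$.

At $z_i$, the derivatives of $X$ of orders $1,\dots,m_i-1$ vanish, and the derivative of order $m_i$ is $-D^{m_i+1}u(\dot z_i,\cdot)$, which takes values in $\tau$. In particular $\nabla X(z_i)$ takes values in $\tau$. So $\nabla v(z_i)=B_iw_i$ for linear maps $B_i$ determined by $u$. Let $\mathcal T_1$ be the space of all $(\dot\eta,v,w_1,\dots,w_r)$ with
$$
\mathcal Lv=0,\qquad v|_{\partial F}=\dot\eta^\perp,\qquad \nabla v(z_i)=B_iw_i .
$$
Since (\ref{eq-onto}) is onto, $\mathcal T_1\to\mathcal E$ has index $2r-4r=-2r$.

The map $\mathcal T_0\to\mathcal T_1$ is injective. Indeed, suppose that $\dot\eta$, $v$ and the $w_i$ vanish. Then $X$ is tangential, and $X=O(|z-z_i|^{m_i})$. Thus, away from the $z_i$, we have $X=du(X_0)$ for a bounded vector field $X_0$ that is tangent to $\partial F$. The linearized conformality equation says that $\bar\partial X_0$ is a constant multiple of the smooth Beltrami differential given by $\dot\ell$. So $X_0$ extends smoothly, and $\dot\ell$ is a trivial deformation. Hence $\dot\ell=0$. Then $X_0$ is holomorphic, and it vanishes because $\chi(F)<0$. It follows that $X$, the $\dot z_i$ and $\dot\kappa$ vanish.

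Consequently $\mathcal T_0\to\mathcal E\times\R^k$ has index at most $-2r-k$, and $\mathcal T\to\mathcal E\times\R^k$ has index at most $1-2r<0$.

\emph{The count.} We apply the Sard--Smale theorem \cite{Sm} to countably many charts. For generic $(\eta,\kappa)$ the perturbed path has no branched solutions, and its solutions form a one-manifold whose boundary consists of non-degenerate solutions at $s=0,1$. The integer $e(u)$ is locally constant on this manifold.

For a single problem, define $Q(\mathcal K)=\sum t^{e(u)}$, summed over the solutions in $\mathcal U$ of a small generic perturbation. This sum is unchanged by a further sufficiently small perturbation. Applying the preceding paragraph to the segment between two small generic perturbations shows that the sum does not depend on the choice. Applying it to a given path proves (1). The other properties follow from the definition and (1).
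\end{proof}

To produce blocks we use the Courant--Lebesgue lemma, in the following form. Suppose that $\Area(u)$ is bounded and that $F$ contains a conformal copy of $[0,R]\times[0,1]$ or of $[0,R]\times S^1$. Then some \emph{cross-cut} $\{x\}\times[0,1]$ or $\{x\}\times S^1$ has image of length $O(R^{-1/2})$. In a compact family of framed curves the area is bounded by (\ref{eq-gb}). By the collar lemma for the double of $F$, a short closed geodesic or a short orthogeodesic has such a collar, with $R$ large.

\begin{lemma}
\label{lem-converge}
Let $(\ell^i,u_i,\phi_i)$ span $c_i$, where $(\rho_i,c_i)\to(\rho,c)$ smoothly and $\ell^i$ converges in $\R_+^m$. Suppose that each point of $\partial\tilde F$ has a neighborhood that all the $\phi_i$ map into one compact interval on which $c$ is injective. Then a subsequence converges smoothly to a harmonic, weakly conformal map $u$, and $u=c\circ\phi$ on the boundary, with $\phi$ smooth and non-decreasing.
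\end{lemma}

\begin{proof}
Apply the Courant--Lebesgue lemma to half-annuli about a boundary point. This gives semicircles of definite size whose images are as short as we like. By the hypothesis on $c$ and by monotonicity, $\phi_i$ has small oscillation between the ends of such a semicircle. Since balls in $H$ are convex, the maximum principle shows that $u_i$ has small oscillation on the enclosed half-disc. In the interior, bounded energy and negative curvature give gradient bounds. So the $u_i$ are locally bounded and equicontinuous.

Suppose that the gradients are unbounded, and rescale about a point where the gradient is largest. In Fermi coordinates about $c_i$ the boundary conditions are Dirichlet and Neumann conditions, so the rescaled maps are bounded in $C^{1,\alpha}$. They have a non-constant limit, contrary to equicontinuity. Hence the gradients are bounded, and elliptic estimates give smooth convergence.
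\end{proof}

The next lemma follows the argument of Schoen and Yau \cite{SY}.

\begin{lemma}
\label{lem-compact}
Let $\rho$ be faithful with convex cocompact image. Let $c_i\to c$, where $c$ is convex and is injective on each component of $\partial\tilde F$, and let $u_i$ span $c_i$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item The $u_i$ converge to a spanning surface of $c$.
\item There are two distinct components of $\partial\tilde F$ whose images under $c$ meet, and the length of the orthogeodesic between them tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $c_i:\partial\tilde F\to H$ are uniformly proper. Suppose that there are orthogeodesics with lengths tending to zero. Their collars contain cross-cuts with short images. Translating by $\Lambda$ and using properness, we may assume that the values of $\phi_i$ at the ends of these cross-cuts converge. This gives (2).

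Closed geodesics of $F$, including its boundary components, cannot become short, because $M_\rho$ has no short essential loops. So if there are no short orthogeodesics, Mumford's compactness theorem gives diffeomorphisms $\vartheta_i$ of $F$ such that $\vartheta_i^*g_{\ell^i}$ subconverges.

By the interior gradient bound, the images under $\rho\circ(\vartheta_i)_*$ of a fixed set of generators move some point $x_i\in H$ a bounded distance. By convex cocompactness, $x_i$ is bounded modulo $\rho(\Lambda)$. So the $\vartheta_i$ represent finitely many outer automorphisms, and hence finitely many isotopy classes. Therefore $\ell^i$ subconverges.

The same bound on displacements, now with the marking fixed, shows that $u_i$ is bounded at an interior point, because $\rho(\Lambda)$ is non-elementary. The energy bound gives arcs of bounded image length from that point to any given boundary line. By properness, monotonicity and equivariance, the $\phi_i$ are locally bounded. Lemmas~\ref{lem-converge} and~\ref{lem-hopf} now give (1).
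\end{proof}

For such $\rho$, the set of all spanning surfaces of an embedded convex framed curve $c$ in $M_\rho$ is therefore a block. We write $Q(c)$ for its count. It is constant along paths of such curves. Twisting the framing by a total of $j$ turns adds $j$ to every Euler number, and so multiplies $Q(c)$ by $t^j$. The sign of a turn depends only on the orientations of $c$ and of the level set.

If $c$ is an embedded framed curve in $\partial\overline M_\rho$, we fix a height with $k>0$ everywhere and put $Q(c)=Q(c^T)$ for large $T$. This is invariant under isotopy of $c$.

\section{Computation of the Count}

Let $\rho_0:\Lambda\to SO_0(2,1)\subset G$ be a convex cocompact Fuchsian representation uniformizing the interior of $F$, and let $\Omega_0\subset S^3$ be its domain of discontinuity. Projection of $S^3\subset\R^2\times\C$ to the Klein disc identifies the conformal boundary with
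$$
N_0=\{(x,w)\in F\times\C:\ |w|^2=r(x)\},
$$
where $r$ is a defining function of $\partial F$. We call $\{w\in\R_{\ge0}\}$ the \emph{page}. Its boundary $c^0=\partial F\times\{0\}$, framed by the normal to the page, is the \emph{binding}.

\begin{theorem}
\label{thm-count}
Let $\rho:\Lambda\to G$ be faithful with convex cocompact image and domain of discontinuity $\Omega_\rho$. If $\Psi:\Omega_0\to\Omega_\rho$ is an equivariant orientation-preserving diffeomorphism, then $Q(\Psi\circ c^0)=1$.
\end{theorem}

\begin{proof}
\emph{Step 1: the Fuchsian case.} Let $\rho=\rho_0$ and let $\Psi$ be the identity. Use a height invariant under the group $O(2)$ that fixes the invariant plane $H^2$ pointwise. Then $(c^0)^T$ lies in $H^2$. So does every spanning surface, because the distance to $H^2$ is convex.

A spanning surface is therefore a holomorphic map of degree one onto the compact surface $\{h\le T\}$ in $\rho_0(\Lambda)\backslash H^2$, with a prescribed marking. There is exactly one such map. Its Jacobi operator is $\Delta-2$, and the framing extends over its normal bundle. Thus $Q(c^0)=1$.

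\emph{Step 2: crossing changes.} Take disjoint bands $a_j\times[-1,1]$ in $F$. The part of $N_0$ over such a band is $S^2\times[-1,1]$. Identify $S^2$ with $\C\cup\{\infty\}$ so that the page is $[0,1]\times[-1,1]$. The binding then consists of the two strands over $0$ and $1$, with constant framings.

Let $\theta:[-1,1]\to[0,2\pi]$ be smooth, non-decreasing, onto and constant near the ends, with $\theta^{-1}(\pi)=\{0\}$. For $y\in(-2,2)^m$, define $c_y$ by replacing the strand over $1$ in the $j$-th band with
$$
x\longmapsto\Big(1+\frac{1+y_j}{2}\big(\exp(i\theta(x))-1\big),\ x\Big),
$$
keeping the constant framing. We have $c_y=c^0$ when all $y_j=-1$. The only double points occur when some $y_j=0$, and then $c_y$ identifies the two ends of $a_j$. So each lift $\alpha$ of $a_j$ has a \emph{crossing point} $p_\alpha\in\Omega_0$. After an equivariant isotopy, we may assume that $\Psi$ is a M\"obius transformation near each crossing point.

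When $y_j=1$, the strand follows the loop $\exp(i\theta)$, which contracts in $S^2\setminus\{0\}$. This gives an isotopy to the curve with $y_j=-1$. A constant vector field on $\C$ has a double zero at $\infty$, so the isotopy changes the framing by $2\epsilon_j$ turns. The sign $\epsilon_j=\pm1$ is independent of the other coordinates and of $\Psi$. Therefore
\begin{equation}
\label{eq-bulb}
\sum_{y\in\{\pm1\}^m}Q(\Psi\circ c_y)=Q(\Psi\circ c^0)\prod_{j=1}^m(1+t^{2\epsilon_j}).
\end{equation}
The ring $\mathbb F_2[t,t^{-1}]$ has no zero divisors. By Step 1, it is enough to prove that the left side is the same for $(\rho,\Psi)$ as for $(\rho_0,\mathrm{id})$.

\emph{Step 3: making the arcs short.} For $\lambda\ge0$, let $\mathcal P_\lambda(\rho)$ be the problem given by the curves $(\Psi\circ c_y)^T$ and the equations
\begin{equation}
\label{eq-constraint}
1-y_j^2=\lambda\ell_j,\qquad j=1,\dots,m .
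\end{equation}
All solutions have $|y_j|\le1$. For $\lambda$ in a compact interval the solutions form a compact set. Indeed, in the second alternative of Lemma~\ref{lem-compact} the short orthogeodesic would be a lift of some $a_j$, and $y_j$ would tend to zero. This contradicts (\ref{eq-constraint}).

By parts (1) and (4) of Lemma~\ref{lem-count}, the count of all solutions of $\mathcal P_\lambda(\rho)$ equals the left side of (\ref{eq-bulb}) for every $\lambda$. For large $\lambda$ we will join $\mathcal P_\lambda(\rho)$ to $\mathcal P_\lambda(\rho_0)$, through representations that need not be discrete.

\emph{Step 4: a path of problems.} Let $D\subset\tilde F$ be a connected fundamental domain that is a union of hexagons. Its frontier consists of arcs $\alpha_i$ and $\gamma_i\alpha_i$, where the $\gamma_i$ form a free basis of $\Lambda$. Let $p_i$ and $p_i'$ be the crossing points of these arcs.

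In $\Omega_0$, take the page over $D$ together with the cylinders $\{z\in\C:|z|\le4\}\times[-1,1]$ at those lifts of the $a_j$ that lie in $D$. This is a collapsible polyhedron, so a smooth regular neighborhood $B$ of it is a ball. Every $c_y$ maps a fixed neighborhood of $D\cap\partial\tilde F$ into $B$.

Any two orientation-preserving embeddings of a ball in $S^3$ are isotopic. Choose an isotopy $\Psi_s:B\to S^3$ from the inclusion to $\Psi|_B$. We may arrange that, near each point $p$ among the $p_i$ and $p_i'$, the map $\Psi_s$ agrees with a smooth path $g_{s,p}$ in $G$.

To see this, choose $g_{s,p}$ so that the germ $g_{s,p}^{-1}\Psi_s$ fixes $p$, has positive definite symmetric derivative there, and is the identity for $s=0,1$. This is possible by the polar decomposition, since for each $s$ the elements satisfying the first two conditions form a coset of a connected subgroup of $G$. Linear interpolation in a chart joins this germ to the identity through germs of diffeomorphisms. Cutting off the vector field that generates this interpolation gives the required correction of $\Psi_s$, and the correction is trivial for $s=0,1$.

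Define $\rho_s(\gamma_i)=g_{s,p_i'}\,\rho_0(\gamma_i)\,g_{s,p_i}^{-1}$. Then $\rho_1=\rho$. Choose a smooth family $r_s$ of defining functions on the closed ball $H\cup S^3$, such that $1/r_0$ and $1/r_1$ agree with the lifts of our two heights near $B$ and $\Psi(B)$ respectively. Using cut-off functions near the points $\Psi_s(p_i')$, we arrange that
\begin{equation}
\label{eq-match}
r_s\circ\rho_s(\gamma_i)=r_s\quad\text{near }\Psi_s(p_i).
\end{equation}

Fix a metric on $\partial F$ and a small $\varepsilon>0$. If all $|y_j|\le\varepsilon$, then $c_y$ maps the $2\varepsilon$-neighborhoods of the ends of $\alpha_i$ close to $p_i$. So the restriction of $\Psi_s\circ c_y$ to the $2\varepsilon$-neighborhood of $D\cap\partial\tilde F$ extends to a $\rho_s$-equivariant framed curve in $S^3$. Push this restriction to the level $1/r_s=T$, for one large $T$ that we also use in Step 3. By (\ref{eq-match}), the result extends to a $\rho_s$-equivariant framed curve $c_{s,y}$ in $H$.

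Let $\mathcal P_{s,\lambda}$ be the problem given by these curves, with $y\in(-\varepsilon,\varepsilon)^m$, and by (\ref{eq-constraint}). Call a solution \emph{pinched} if $\phi$ moves each end of each lift of each $a_j$ by less than $\varepsilon$. This is an open condition.

\emph{Step 5: for large $\lambda$, the pinched solutions form a compact set.} Consider pinched solutions, for any values of $s$, with $\lambda\to\infty$. Their areas are bounded, and $\ell_j\le1/\lambda$. Each half of the collar of $a_j$ lies in a hexagon, which we may lift to $D$. It contains a cross-cut, at conformal distance at least one from $a_j$, whose image has length tending to zero.

The ends of this cross-cut lie on two boundary sides of the hexagon. Since the solution is pinched, $\phi$ maps them into the closed $\varepsilon$-neighborhoods of these two sides. The map $c_{s,y}$ is injective on the union of the two neighborhoods, except that it identifies the ends of the lift of $a_j$ when $y_j=0$. It follows that $y_j\to0$, and that the values of $\phi$ at the ends of the cross-cut tend to the ends of that lift.

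By monotonicity, the same holds for the values of $\phi$ between the two cross-cuts on either side of $a_j$. By the maximum principle, the image of the rectangle between these cross-cuts shrinks to the double point of $c_{s,0}$.

Now fix $\lambda$ so large that every pinched solution has the following three properties. First, $|y_j|\le\varepsilon/2$. Second, $\phi$ maps the two boundary sides of each such rectangle to within $\varepsilon/2$ of the ends of the corresponding lift of $a_j$. Third, $u(\alpha_i)$ lies in a fixed compact part of the region where (\ref{eq-match}) holds.

By (\ref{eq-constraint}), $\ell$ stays in a compact set. So any sequence of pinched solutions has a subsequence to which Lemma~\ref{lem-converge} applies. Let $u$ be the limit, and let $f_s=\zeta(1/r_s)$ be the convex function associated with the height $1/r_s$ on $H$. By (\ref{eq-match}) and the third property, $f_s\circ u|_D$ extends to a smooth $\Lambda$-invariant function on $\tilde F$. This function is subharmonic, and constant on the boundary. The proof of Lemma~\ref{lem-hopf} shows that $u$ is a solution, and it is pinched by the second property.

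Thus the pinched solutions form a compact open set over $s\in[0,1]$, and their count does not depend on $s$.

Finally, for large $\lambda$ every solution of $\mathcal P_\lambda(\rho)$ is a pinched solution of $\mathcal P_{1,\lambda}$. Indeed, the curves are now proper, and the two boundary lines joined by a lift of $a_j$ have images that approach each other only at the corresponding double point. So the cross-cut argument applies with no assumption on $\phi$. The same holds for $\mathcal P_\lambda(\rho_0)$ and $\mathcal P_{0,\lambda}$. Hence $\mathcal P_\lambda(\rho)$ and $\mathcal P_\lambda(\rho_0)$ have the same count, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}

Let $M=\Gamma\backslash H$, and identify $\Gamma$ with $\pi_1(\Sigma)$. Passing to a subgroup of finite index multiplies $e$ and $\chi(\Sigma)$ by the index and does not change $\delta$, so we may do this freely.

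We first find large subsurfaces that carry no parabolic elements. The group $\Gamma$ has finitely many conjugacy classes of maximal parabolic subgroups, all infinite cyclic. By Scott's theorem \cite{Sc}, a generator of each is represented by a simple closed curve in some finite cover of $\Sigma$. After a further double cover, this curve is non-separating. Replace $\Gamma$ by a normal subgroup of finite index contained in the groups of all these covers. Then every parabolic element is non-zero in $H_1(\Sigma,\mathbb Q)$.

Choose a primitive class in $H^1(\Sigma,\mathbb Z)$ that vanishes on no parabolic element. It is dual to a simple closed curve $\gamma$. In the corresponding infinite cyclic cover, let $F$ be the union of $n$ consecutive copies of $\Sigma$ cut along $\gamma$. Then $\chi(F)=n\chi(\Sigma)$, and $\Lambda=\pi_1(F)\subset\Gamma$ has no parabolic elements.

Finitely generated subgroups of surface groups are undistorted, and a finitely generated undistorted subgroup of a geometrically finite group is geometrically finite \cite{Hr}. So $\Lambda$ is convex cocompact. Let $\rho$ be its inclusion in $G$, and let $N=\partial\overline M_\rho$.

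Outside a compact set, $\overline M$ is a finite union of standard cusp regions \cite{Bo}. Since the cusps have rank one, each region is a bundle over a circle whose fiber is a closed half-space of $\R^3$ with a half-ball removed. Add a point at infinity to each fiber. This makes $M$ the interior of a compact manifold $\widehat M$, whose boundary is $\Gamma\backslash\Omega$ together with finitely many circles.

We use the following consequence of Waldhausen's theorem \cite{Wa} and the Poincar\'e conjecture \cite{MT}. Consider a homotopy equivalence from a compact orientable three-manifold to an orientable Haken manifold with empty or incompressible boundary. If it restricts to a diffeomorphism of the boundaries, then it is homotopic to a diffeomorphism relative to the boundary.

Let $\overline E$ be the closed disc bundle of $E$. The manifolds $\widehat M$ and $\overline E$ have homeomorphic interiors, so $(\widehat M,\partial\widehat M)$ and $(\overline E,\partial\overline E)$ are homotopy equivalent pairs. By the fact just recalled, we may identify $\partial\widehat M$ with the circle bundle $\partial\overline E$ and choose a homotopy equivalence $\Phi:\widehat M\to\overline E$ relative to a collar of this common boundary. We may assume that $\Phi$, its homotopy inverse and the two homotopies all preserve interiors.

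Let $b$ be a section of $\partial\overline E$ over $\gamma$ that avoids the added circles, framed by the direction of the fibers. It is a framed curve in $\Gamma\backslash\Omega$, and it does not depend on $n$. Its two lifts over $\partial F$ form an embedded framed curve $c$ in $\Lambda\backslash\Omega\subset N$.

\begin{lemma}
\label{lem-topology}
$Q(c)=t^{\pm ne}$.
\end{lemma}

\begin{proof}
The cover of $\overline E$ with group $\Lambda$ is a trivial disc bundle over a surface diffeomorphic to the interior of $F$. We identify it with the complement of the binding in $\{(x,w)\in F\times\C:|w|^2\le r(x)\}$. This compactifies the cover $E_\Lambda$ of $E$ by the boundary $N_0$. Let $c^*\subset N_0$ be the framed curve formed by the two lifts of $b$.

Each component of $c^*$ lies on the boundary of a solid torus about a component of the binding, and the fibers are the meridians of this torus. Up to isotopy the component has the form $(x,\exp(iq x))$, with framing $i\exp(iqx)$. Shrinking it radially turns it into the component of the binding, with the framing twisted $q$ times. The sum of the two integers $q$ is the obstruction to extending the section over $F$, which is $\pm ne$. So $c^*$ is isotopic to the binding with its framing twisted $\pm ne$ times.

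By Theorem~\ref{thm-count}, it remains to find an orientation-preserving diffeomorphism $N_0\to N$ that takes $c^*$ to $c$ and respects the homomorphisms of the fundamental groups to $\Lambda$.

Let $V$ be a small open tubular neighborhood of $c$, which we identify with one of $c^*$. Put $X=N\setminus V$ and $X_0=N_0\setminus V\cong F\times S^1$. The map $\Phi$ lifts to a proper homotopy equivalence $M_\rho\cup V\to E_\Lambda\cup V$. These two spaces are compact manifolds with the subsets $X$ and $X_0$ of their boundaries removed. So they have cofinal families of neighborhoods of infinity with the homotopy types of $X$ and $X_0$.

Push $X$ slightly into a collar, apply the lift of $\Phi$, and retract to $X_0$. We obtain a homotopy equivalence $X\to X_0$ that is the identity on the boundary and respects the homomorphisms to $\Lambda$. It is homotopic to a diffeomorphism relative to the boundary. Extend this diffeomorphism by the identity of $V$, and take its inverse. If the result reverses orientation, replace $w$ by $\bar w$ in the identification made at the start.
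\end{proof}

Choose a height $h$ on $M$ with $k>0$ along $b$, and fix $T$ so that $b^{T'}$ is embedded and convex for all $T'\ge T$. These choices do not depend on $n$. The pull-back of $h$ to $M_\rho$ gives a path of embedded convex curves $c^{T'}$, $T'\ge T$. For large $T'$ they coincide with the curves defined by a height on $M_\rho$ that has $k>0$ everywhere and agrees with this pull-back near $c$. Hence $Q(c^T)=t^{\pm ne}$, by Lemma~\ref{lem-topology}.

By part (2) of Lemma~\ref{lem-count}, the curve $c^T$ has a spanning surface $u$ to which Theorem~\ref{thm-twistor} applies with $d=\pm ne$. A neighborhood of $c^T$ consists of two copies of a fixed neighborhood of $b^T$. Therefore
\begin{equation}
\label{eq-final}
n|e|+\frac1{2\pi}\Area(u)\le n|\chi(\Sigma)|+C\sqrt n ,
\end{equation}
with $C$ independent of $n$.

Project $u$ to $M$ and glue its two boundary circles along $b^T$. The resulting surface $\Sigma'$ is homeomorphic to the $n$-fold cyclic cover of $\Sigma$, whose group is an HNN extension of $\Lambda$. The induced homomorphism to $\Gamma$ is the inclusion on $\Lambda$. It takes the stable letter to an element that conjugates one boundary generator to the other, and such an element differs from the usual stable letter by a power of a boundary generator. So the homomorphism is injective, and Lemma~\ref{lem-area} applies.

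Combining that lemma with (\ref{eq-final}), we get, for every $s>\delta$,
$$
n|e|+n|\chi(\Sigma)|\,\frac{s+1}{2s^2}\le n|\chi(\Sigma)|+C\sqrt n+\frac{\operatorname{length}(b^T)}{2\pi}.
$$
Divide by $n$, let $n\to\infty$, and then let $s\to\delta$. This proves (1). The function $(\delta+1)/(2\delta^2)$ is decreasing and equals $2/9$ at $\delta=3$, so (2) follows from $\delta<3$. \qed

\end{document}
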